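# Exponentially small splitting and topological rigidity: The zero-Hopf bifurcation of elliptic type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the topological classification of real-analytic zero-Hopf bifurcations of co-dimension two. For an open set of quadratic parts we prove the following rigidity theorem. Suppose that the center-like manifolds of the singularity are non-analytic, which is the generic condition behind exponentially small splitting. Then the topological type of the unfolding determines the singularity up to real-analytic orbital equivalence. In particular, all formal invariants and the size of the Stokes constant are topological invariants of the bifurcation, and no finite jet determines it. The proof recovers the complex Stokes map from a real return map by a nonlinear Birkhoff factorization.

## 1. Introduction

A zero-Hopf singularity is an equilibrium of a vector field in $\mathbb R^3$ with one zero eigenvalue and a pair of nonzero imaginary ones. A generic real-analytic unfolding $X_\lambda$, $\lambda=(\mu,\nu)$, can be written as
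$$
\begin{aligned}
\dot x&=x^2-\mu+a(y^2+z^2)+F,\\
\dot y&=(\nu-bx)y+z+G,\\
\dot z&=(\nu-bx)z-y+H,
\end{aligned}\tag{1.1}
$$
where $F,G,H$ are real-analytic and of third order in $(x,y,z,\mu,\nu)$, see [3, 10]. We write $F_0$ for the coefficient of $x^3$ in $F$.

The field $X_0$ has a unique formal invariant curve $(y,z)=\widehat\psi(x)$. Its Borel sums $\psi_0^\pm$ along the positive and negative real axes are the *unperturbed manifolds* of [10, Lemma 2.1]. They are non-analytic at the origin exactly when $\widehat\psi$ diverges, and this is the generic case [10, Remark 1.4]. For $b>0$, Kristiansen [10] showed that this non-analyticity causes the exponentially small splitting computed by Baldomá, Castejón and Seara [3].

Such terms matter because the formal normal form of (1.1) is rotationally symmetric, and therefore misses part of the bifurcation [8, 11]. The planar amplitude system is well understood [17]. For $a,b>0$, the terms beyond all orders create Shilnikov orbits [4, 7]. This leads to the question that we address: *how much of the higher order and beyond-all-orders information does the topological type of the bifurcation retain?*

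We answer it for
$$a<0,\qquad b<-2.\tag{1.2}$$
We call these singularities elliptic, since an open family of homoclinic loops accumulates at the origin. They all belong to a single one of Takens' types [16]. The answer is that, generically, all the information about $X_0$ is retained.

### 1.1. Main results

We use the standard equivalence of local families [1]. Two unfoldings are *topologically equivalent* if there is a germ of homeomorphism $(p,\lambda)\mapsto(\mathfrak h_\lambda(p),\phi(\lambda))$ of $(\mathbb R^3\times\mathbb R^2,0)$ such that $\mathfrak h_\lambda$ maps oriented orbits of $X_\lambda$ to oriented orbits of $\widetilde X_{\phi(\lambda)}$.

**Theorem 1.1.** *Let $X_\lambda$ and $\widetilde X_\lambda$ be real-analytic unfoldings of the form (1.1), each satisfying (1.2). Suppose that the unperturbed manifolds of $X_0$ are non-analytic. If the unfoldings are topologically equivalent, then there are a germ of real-analytic diffeomorphism $h$ of $(\mathbb R^3,0)$ and a real-analytic germ $u>0$ such that*
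$$Dh\cdot X_0=u\cdot\widetilde X_0\circ h .$$

No relation between the coefficients of the two families is assumed.

**Corollary 1.2.** *Let $X_\lambda$ be as in Theorem 1.1. Among unfoldings satisfying (1.1) and (1.2), the following holds.*

1. *The numbers $b$ and $F_0$, the formal orbital class of $X_0$, and the Stokes constant*
$$C_0=\sqrt{-a}\,\lim_{v\to0^+}v^{b}e^{1/v}\,|\psi_0^+(iv)-\psi_0^-(iv)|$$
*are topological invariants of $X_\lambda$.*
2. *$X_\lambda$ is not topologically equivalent to any rotationally symmetric analytic unfolding. In particular, it is not equivalent to any truncation of its normal form.*
3. *For every $k$, the unfolding $X_\lambda$ lies on a curve of pairwise non-equivalent unfoldings with the same $k$-jet.*

**Remark 1.3.** The non-analyticity cannot be dropped. Take $F=G=H=0$ and $\zeta=y-iz$. Apply the homeomorphism $\zeta\mapsto\zeta|\zeta|^{i\alpha}$ and divide by $1+\alpha(\nu-bx)$. This gives an unfolding (1.1) with $F_0=\alpha b$. The holonomy of the invariant $x$-axis has multipliers $e^{-2\pi ib\pm2\pi F_0}$, so the two singularities are not analytically equivalent when $\alpha\neq0$.

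**Remark 1.4.** The proof uses the continuity of $\mathfrak h_\lambda$ in $\lambda$. It also uses (1.2), and we make no claim for the case $b>0$ of [3, 10]. We do not assert a converse, nor that the unfoldings themselves are analytically equivalent.

### 1.2. A summary of our approach

The orbits of $X_0$ that leave the origin are labelled by a number $W_+\in\mathbb C$, and those that enter it by $W_-\in\mathbb C$. For $\mu<0$ there is no equilibrium, and orbits pass from the incoming to the outgoing side. As $\lambda\to0$, these passages accumulate on all the maps $W_+=\Lambda W_-$, $\Lambda\in\mathbb C^*$. A topological equivalence must respect this group, so it acts on $W_\pm$ by a complex power map.

The homoclinic loops define a real return map $W_-=\mathcal E(W_+)$. Its deviation from rotational symmetry is exponentially small in the size of the loop. We factor it into two maps, each holomorphic on half a cylinder. When the size of the loop is continued to imaginary values, the factors recombine into the Stokes map of the unperturbed manifolds.

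If these manifolds are non-analytic, a Phragmén–Lindelöf argument forces the power map to be a rotation. The two singularities then have the same return map and the same Stokes map. The return map gives a formal equivalence, and the Stokes map gives its convergence.

### 1.3. Discussion

The closest earlier result is due to Ribón [15]. He proved that a topological conjugacy between generic unfoldings of resonant diffeomorphisms of $(\mathbb C,0)$ is holomorphic or anti-holomorphic at the unperturbed parameter. Our first step follows his use of limits of long orbits. That mechanism is the parabolic implosion of Lavaurs [12], see also [2, 5] for two complex dimensions, and it underlies the rigidity of saddle-nodes in [14]. Functional invariants of global planar bifurcations appear in [9].

In [15] the conjugacy acts on the complex domain, where the analytic invariants live. Our homeomorphism acts only on $\mathbb R^3$, whereas the Stokes map lives over imaginary $x$. Bridging this gap is the main new step.

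Lemmas 2.1 and 2.3 are elementary versions of sectorial normalization, compare [6]. We take the unperturbed manifolds and the language of elliptic and hyperbolic paths from [10].

### 1.4. Overview

Section 2 constructs $W_\pm$ and the Stokes map. Section 3 describes the passage near the origin. In Section 4 we blow up the loops and compute the return map. Section 5 relates the return map to the Stokes map, and Section 6 completes the proofs.

## 2. The unperturbed system: Sectorial first integrals

Put $\beta=-b>2$ and $\kappa=\beta-1>1$. Scale $(y,z)$ so that $a=-1$, and let $\zeta=y-iz$, $\eta=y+iz$. Normalizing to order $N$ and dividing by the angular velocity gives
$$
\dot x=f+O_{N+1},\qquad \dot\zeta=(i+g)\zeta+O_{N+1},\qquad \dot\eta=(-i+g)\eta+O_{N+1}.\tag{2.1}
$$
Here $O_j=O(|(x,\zeta,\eta,\lambda)|^j)$, and $f,g$ are real polynomials in $(x,\zeta\eta,\lambda)$ with
$$f=x^2-\mu-\zeta\eta+O_3,\qquad g=\nu+\beta x+O_2,\qquad f(x,0,0)=x^2+F_0x^3+O(x^4).$$
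We treat $\widetilde X_\lambda$ in the same way and mark its objects with a tilde. The symbol $N_0$ denotes a number that depends only on $\beta,\tilde\beta$ and may be increased finitely many times. We take $N$ much larger than $N_0$.

In this section $\lambda=0$. A *tube* is a set
$$\{0<|x|<\delta,\ \ |\zeta|,|\eta|<M|x|^\beta\},$$
where $M$ is arbitrary and $\delta$ is small, depending on $M$. Over the sectors $S^\pm=\{|\arg(\pm x)|<3\pi/4\}$ we define
$$E_\pm(x)=\operatorname{diag}\big(e^{-i/x}(\pm x)^{\beta-iF_0},\ e^{i/x}(\pm x)^{\beta+iF_0}\big).$$

**Lemma 2.1.** *On the part of a tube over $S^\pm$, the field $X_0$ has holomorphic first integrals $\mathbf W_\pm=(W_\pm,W_\pm^*)$ such that*
$$\mathbf N_\pm:=E_\pm\mathbf W_\pm=(\zeta,\eta)+O(|x|^{\beta+1}).\tag{2.2}$$

*Proof.* Drop the index on $E$. Since $2\beta-4>0$, the vector $\mathbf z=(\zeta,\eta)$ satisfies $d\mathbf z/dx=E'E^{-1}\mathbf z+O(|x|^\beta)$ in any tube.

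Continue a solution along the path $1/x'=1/x\pm\tau$, $\tau\ge0$, which has length $O(|x|)$. On this path both entries of $E(x)E(x')^{-1}$ have modulus comparable to $|x/x'|^\beta$. Hence $E(x)E(x')^{-1}\mathbf z(x')$ has $x'$-derivative $O(|x|^\beta)$. The solution therefore stays in a larger tube, and this quantity converges locally uniformly as $\tau\to\infty$. Its limit $\mathbf N_\pm$ satisfies (2.2), and $E^{-1}\mathbf N_\pm$ is constant along solutions. ∎

By Cauchy estimates on a larger tube, $(x,\mathbf N_\pm)$ are coordinates. By (2.2),
$$\mathbf W_\pm=\lim E_\pm^{-1}(\zeta,\eta)\tag{2.3}$$
along any solution in a tube for which $x\to0$ in $S^\pm$ with $\operatorname{Im}(1/x)$ bounded. At real points, $W_\pm^*=\overline{W_\pm}$. In the coordinates (2.1) we have $\widehat\psi=O(x^{N+1})$, so the unperturbed manifolds are the curves $\mathbf W_\pm=0$.

We call a real orbit *outgoing* if it tends to the origin as $t\to-\infty$, and *incoming* if it does so as $t\to+\infty$.

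**Lemma 2.2.** *The germs at the origin of outgoing orbits are labelled bijectively by $W_+\in\mathbb C$, and those of incoming orbits by $W_-\in\mathbb C$. Each label is a continuous function on an open subset of $\mathbb R^3$.*

*Proof.* By Lemma 2.1, it suffices to show that such an orbit eventually lies in a tube, with $x$ of the appropriate sign. Consider an incoming orbit, and put $r=|\zeta|$, $\varrho^2=x^2+r^2$, $c=x/\varrho$. Then
$$\dot c=-\varrho(1-c^2)(1-c^2+\kappa c^2)+O(\varrho^2).$$
Since $\dot\varrho=O(\varrho^2)$, we have $\int\varrho\,dt=\infty$. Thus $c\to\pm1$. The limit $+1$ is impossible, because it gives $x>0$ and $\dot x>0$. So $x<0$ and $r=o(|x|)$, and
$$\frac{dr}{d|x|}=\frac{\beta+O(|x|+r^2/x^2)}{|x|}\,r+O(|x|^{N-1}).$$
This gives first $r=O(|x|^{3/2})$ and then $r=O(|x|^\beta)$. Outgoing orbits are treated by reversing time. ∎

On the lower component of $S^+\cap S^-$ we have $E_-=E_+D$, where
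$$D=\operatorname{diag}(e^{i\pi(\beta-iF_0)},e^{i\pi(\beta+iF_0)}).$$

**Lemma 2.3.** *Over this component, $D^{-1}\mathbf W_+=\mathcal S(\mathbf W_-)$, where*
$$\mathcal S(W,W^*)=\big(W+W^2\mathcal G_1(W,v),\ W^*+\mathcal G_2(W,v)\big),\qquad v=WW^*,$$
*and $\mathcal G_1,\mathcal G_2$ are holomorphic near $\{0\}\times\mathbb C$. In particular, the product of the two components of $\mathcal S$ is*
$$v+\mathcal C(v)W+O(W^2)\tag{2.4}$$
*with $\mathcal C$ entire. If the unperturbed manifolds are non-analytic, then $\mathcal C(0)\ne0$.*

*Proof.* Expand $D^{-1}\mathbf W_+-\mathbf W_-=E_-^{-1}(\mathbf N_+-\mathbf N_-)$ in monomials $W_-^j(W_-^*)^k$. The coefficients do not depend on $x$, since this is a first integral.

Apply Cauchy estimates and (2.2) at $x=-i|x|$. The coefficients of the two components are $O(|x|e^{(j-k-1)/|x|})$ and $O(|x|e^{(j-k+1)/|x|})$. They therefore vanish unless $j-k\ge2$ and $j-k\ge0$, respectively. Since $M$ is arbitrary, the resulting series in $(W,v)$ converge for $v$ in any given disc and $W$ small.

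Finally, $\mathcal S(0,0)=(0,\mathcal C(0))$. If this vanishes, the curves $\mathbf W_\pm=0$ agree over the lower component, and by reality over the upper one. They are then analytic at $0$ by the removable singularity theorem. ∎

We call $\mathcal S$ the *Stokes map*.

## 3. The perturbed system: Passage near the origin

Let $\lambda_n\to0$. A sequence of orbit segments of $X_{\lambda_n}$, lying in a small neighborhood of the origin, is a *passage from $W$ to $W'$* if:

- the initial points converge to a point of the incoming orbit $W_-=W$, and the end points converge to a point of the outgoing orbit $W_+=W'$;
- the half-orbits joining these two points to the origin lie in $\{x<0\}$ and $\{x>0\}$, respectively;
- the segments accumulate only on these half-orbits and at the origin.

We call $(\lambda_n)$ *regular* if $\mu_n=-\epsilon_n^2$ with $\epsilon_n>0$ and $\nu_n/\epsilon_n$ bounded.

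**Lemma 3.1.**

(a) *Every regular sequence has a subsequence with a multiplier $\Lambda\in\mathbb C^*$, in the following sense: every passage has $W'=\Lambda W$, and for each $W$ there are passages from $W$ in arbitrarily small neighborhoods of the origin. Every $\Lambda\in\mathbb C^*$ occurs as a multiplier.*

(b) *Suppose $\mu_n/\nu_n^2\to0$. Then every passage has $W'=0$ if $\nu_n<0$, and $W=0$ if $\nu_n>0$.*

*Proof.* For small $\delta$, the segments of a passage meet $\{x=\mp\delta\}$ at points that converge to the two half-orbits. By (2.2), the limiting values of $\zeta$ are
$$\delta^{\beta-iF_0}e^{i/\delta}(W+O(\delta))\quad\text{and}\quad\delta^{\beta-iF_0}e^{-i/\delta}(W'+O(\delta)).\tag{3.1}$$
Write $f_0=f(x,0,\lambda_n)$ and $g_0=g(x,0,\lambda_n)$. Below, $o(1)$ refers to $n\to\infty$.

(a) Let $\varrho=(x^2+\epsilon_n^2)^{1/2}$, so that $f_0=\varrho^2(1+O(\varrho))$. For $|\zeta|\le M\varrho^\beta$,
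$$\frac{d\zeta}{dx}=\frac{i+g_0}{f_0}\zeta+O(\varrho^\beta),\qquad \frac{g_0}{f_0}=\frac{\nu_n+\beta x}{\varrho^2}+O(1).\tag{3.2}$$
The linear part has a solution of modulus comparable to $\varrho^\beta$. By variation of constants, a solution with $\zeta(-\delta)=O(\delta^\beta)$ stays in such a region up to $x=\delta$, and
$$\zeta(\delta)=\zeta(-\delta)\exp\int_{-\delta}^{\delta}\frac{i+g_0}{f_0}\,dx+O(\delta^{\beta+1}).$$
The integral equals
$$\pi\nu_n/\epsilon_n+i\Theta(\lambda_n)-2i/\delta+O(\delta)+o(1),$$
where $\Theta$ is $\int_{-\delta_0}^{\delta_0}dx/f_0$ plus a constant, for a fixed small $\delta_0$.

Choose a subsequence on which $\exp(\pi\nu_n/\epsilon_n+i\Theta(\lambda_n))\to\Lambda$. Using (3.1) and letting $\delta\to0$, we get $W'=\Lambda W$. The solutions just constructed provide the required passages. Along each curve $\nu/\epsilon=\text{const}$, the function $\Theta$ is continuous and tends to infinity, so every $\Lambda$ occurs.

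(b) Let $\varepsilon=-\nu_n>0$ and fix $0<k<1/(2\beta)$. On $k\varepsilon\le|x|\le\delta$, the first equation in (3.2) holds with $\varrho=|x|$ and constants depending on $k$. There
$$g_0/f_0=\beta/x-\varepsilon/x^2+O_k(1+|\mu_n|/|x|^3).$$
Hence $|\zeta||x|^{-\beta}e^{-\varepsilon/x}$ changes by $O_k(\delta)+o(1)$ on each of $[-\delta,-k\varepsilon]$ and $[k\varepsilon,\delta]$.

The segments therefore enter the cylinder
$$|x|\le k\varepsilon,\qquad |\zeta|\le(|W|+1)(k\varepsilon)^\beta .$$
The field points inward on its left face. It also points inward on the lateral boundary, where $g<-\varepsilon/2$ and the remainder is $O(\varepsilon^{N+1})$. So the segments leave through $x=k\varepsilon$. It follows that $|W'|\le(|W|+1)e^{-1/k}+O_k(\delta)$. Now let $\delta\to0$ and then $k\to0$.

The substitution $(t,x,\zeta,\nu)\mapsto(-t,-x,\bar\zeta,-\nu)$ preserves the form (2.1) and gives the case $\nu_n>0$. ∎

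From now on, the two unfoldings are topologically equivalent. By Lemma 2.2, the map $\mathfrak h_0$ induces homeomorphisms $\chi_\pm$ of $\mathbb C$ with $\widetilde W_\pm\circ\mathfrak h_0=\chi_\pm\circ W_\pm$.

**Proposition 3.2.** *There are $c_\pm\in\mathbb C^*$, $\gamma>0$, $\alpha\in\mathbb R$ and $\varsigma\in\{1,-1\}$ such that*
$$\chi_\pm(W)=c_\pm|W|^{\gamma+i\alpha}(W/|W|)^{\varsigma}.$$

*Proof.* Take a regular sequence $\lambda_n$ with multiplier $\Lambda$, and put $\tilde\lambda_n=\phi(\lambda_n)$. Passages close enough to the origin are mapped to passages. So for every $W$, the sequence $\tilde\lambda_n$ has a passage from $\chi_-(W)$ to $\chi_+(\Lambda W)$.

By Lemma 3.1(b), no subsequence has $\tilde\mu_n/\tilde\nu_n^2\to0$. Nor does any subsequence have $\tilde\mu_n>0$ and $\tilde\nu_n=O(\tilde\mu_n^{1/2})$. In that case $\widetilde X_{\tilde\lambda_n}$ would have equilibria tending to the origin, while $X_{\lambda_n}$ has none. Thus $\tilde\lambda_n$ is regular for large $n$, and
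$$\chi_+(\Lambda W)=\widetilde\Lambda(\Lambda)\,\chi_-(W)\qquad\text{for all }W.$$

Taking $\Lambda=1$ shows that $\chi_+$ is a constant multiple of $\chi_-$. Injectivity then gives $\chi_-(0)=0$, and $\chi_-/\chi_-(1)$ is a continuous automorphism of the group $\mathbb C^*$. These automorphisms have the stated form, and $\gamma>0$ by continuity at $0$. ∎

## 4. Blowup: The homoclinic loops

We return to $\lambda=0$. With $\zeta=re^{i\theta}$ and $\eta=re^{-i\theta}$, the polynomial part of (2.1) becomes $P+\partial_\theta$. The planar field $P$ has quadratic part
$$Q=(x^2-r^2)\partial_x+\beta xr\,\partial_r .$$
The field $Q$ has the first integral
$$\mathcal I=r^{-1/\kappa}(r^2+\kappa x^2)^m,\qquad m=\tfrac12+\tfrac1{2\kappa}\in(\tfrac12,1),$$
which is homogeneous of degree one.

### 4.1. The scaling chart

Let $\Gamma(s,\sigma)=(\Gamma_1,\Gamma_2)$ solve $\partial_s\Gamma=\sigma^{-2}P(\sigma\Gamma)$ with $\Gamma(0,\sigma)=(0,1)$. We use the chart
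$$(x,r)=\sigma\,\Gamma(s,\sigma),$$
in which $P=\sigma\partial_s$ and $\sigma$ is the size of the loop. The triples $(s,\sigma,\theta)$ and $(-s,-\sigma,\theta+\pi)$ represent the same point.

Put $\ell=\int_0^{1/\sqrt\kappa}(1-\kappa w^2)^{m-1}dw$. We build a simply connected Riemann domain $\Omega$ from the strip $|\operatorname{Im}s|<\ell$ by attaching the sector
$$s\ne i\ell,\qquad 0\le\arg(s-i\ell)<\pi/2+\pi/\kappa,$$
together with its three reflections in the coordinate axes. The four sectors are kept distinct.

The domain $\Omega$ has a right end and a left end. A subset is *admissible* if it lies in the union of a compact set and two sets $\{|s|\ge R,\ |\arg(\pm s)|\le\vartheta\}$, with $\vartheta<\pi/2+\pi/\kappa$ and $R$ large. We write $\langle s\rangle=1+|s|$.

**Lemma 4.1.** *On each admissible set, $\Gamma$ is holomorphic for $\sigma$ in a small disc, with $|\Gamma|=O(\langle s\rangle^{-1})$ and $|\Gamma_2|\asymp\langle s\rangle^{-\beta}$. At the right end, $s\Gamma_1\to-1$, and the limits*
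$$U(\sigma)=\lim\log\frac{\Gamma_2}{(-\Gamma_1)^\beta},\qquad V(\sigma)=\lim\Big(s+\frac1{\Gamma_1}+F_0\sigma\log(-\Gamma_1)\Big)$$
*exist uniformly. They are real-analytic, $U(0)$ and $V(0)$ depend only on $\kappa$, and $V(0)<0$.*

*Proof.* First let $\sigma=0$, and put $q=-\Gamma_1/\Gamma_2$. Then
$$\Gamma_2=(1+\kappa q^2)^{-m},\qquad s=\int_0^q(1+\kappa w^2)^{m-1}dw .$$
This Schwarz–Christoffel integral maps $\operatorname{Re}q>0$ onto the unbounded polygon with base $[-i\ell,i\ell]$ and two angles $m\pi$.

Let $\Sigma=[-i/\sqrt\kappa,i/\sqrt\kappa]$. In the flat metric $|ds|$, the set $\mathbb C\setminus\Sigma$ thus consists of two half-strips and two sectors of opening $\pi/\kappa$. The distance to $\Sigma$ is a $C^1$ function. It is linear on the half-strips and equals the distance to the vertex on the sectors, so it is convex along geodesics. A geodesic on which it starts with positive slope therefore never returns to $\Sigma$, and escapes at a linear rate.

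This applies to every geodesic that leaves a vertex at an angle in $[0,\pi/2+\pi/\kappa)$ from the edge of a half-strip, measured into the adjacent sector. Hence $q(s)$ extends to $\Omega$, avoids $\pm i/\sqrt\kappa$, and tends to infinity at the ends of admissible sets. With $T=-1/\Gamma_1$ and $w=\Gamma_2/\Gamma_1$ we have $T'=1-w^2$. So $w\to0$ and $T/s\to1$.

For small $\sigma$, regular perturbation applies on compact sets. At the ends,
$$T'=1-\sigma F_0/T+O(|w|^2+|T|^{-2}),\qquad w'/w=-\big(\kappa+O(|w|^2+|T|^{-1})\big)/T .$$
Integrate outward along radial rays from $|s|=R$, with $R$ large. Then $T/s-1$ stays small, and $w=O(1/|s|)$ because $\kappa>1$. The two expressions defining $U$ and $V$ have derivatives $O(|w|^2+|T|^{-2})=O(|s|^{-2})$. This proves the limits and the bounds. The left end follows by symmetry. Finally, since $m<1$,
$$V(0)=\int_0^\infty\big[(1+\kappa w^2)^{m-1}-(\kappa w^2)^{m-1}\big]dw<0 .\qquad∎$$

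### 4.2. Elliptic paths

We call a function *negligible* if it is $O((|\sigma|/\langle s\rangle)^{N-N_0})$ on admissible sets, for $|\operatorname{Im}\theta|<1$. If no $s$ is involved, we mean $O(|\sigma|^{N-N_0})$.

The divergence of $Q$ is $(\beta+2)x$. By Liouville's formula and Lemma 4.1, the inverse Jacobian of $(s,\sigma)\mapsto(x,r)$ is $O(|\sigma|^{-1}\langle s\rangle^{\beta+3})$. Also $1/r=O(|\sigma|^{-1}\langle s\rangle^\beta)$. The remainder in (2.1) is therefore negligible in the chart.

Introduce the phase $\omega=\theta-s/\sigma$. After division by $\dot\theta$, the field $X_0$ becomes
$$(\dot\omega,\dot\sigma)=R(s,\sigma,\theta),\qquad\dot\theta=1,\tag{4.1}$$
with $R$ holomorphic, $2\pi$-periodic in $\theta$ and negligible. Below, maps of $(\omega,\sigma)$ are considered with $\omega$ modulo $2\pi$. We set
$$\mathbf A(\omega,\sigma)=(Ae^{i\omega},A^*e^{-i\omega}),\qquad A=\sigma^{-\kappa+iF_0}e^{U+iV/\sigma},\qquad A^*=\sigma^{-\kappa-iF_0}e^{U-iV/\sigma}.$$

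**Lemma 4.2.** *Fix an admissible set and $c>0$. Consider points with $|\sigma|$ small for which the ray $s\mp\sigma\tau$, $\tau\geq0$, lies in this set and satisfies $\langle s\mp\sigma\tau\rangle\ge c(\langle s\rangle+|\sigma|\tau)$. Then $(\omega,\sigma)$ has a limit $\Phi_\pm$ along the orbit of (4.1) as $t\to\mp\infty$. The function $\Phi_\pm$ is a holomorphic first integral, and $\Phi_\pm-(\omega,\sigma)$ is negligible.*

*If the ray goes to the right end, then on the tail of the orbit*
$$\mathbf W_-=\mathbf A\circ\Phi_-,\qquad\text{respectively}\qquad D^{-1}\mathbf W_+=\mathbf A\circ\Phi_+ .\tag{4.2}$$
*Here $\arg\sigma$ is chosen so that the direction of the ray is $\arg\sigma$, respectively $\arg\sigma-\pi$.*

*Proof.* As long as the orbit stays in a thin conical neighborhood of the ray, the integral of $|R|$ along it is negligible. Since $s=\sigma(\theta-\omega)$, the orbit cannot leave this neighborhood. This gives $\Phi_\pm$ as a uniform limit.

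At the right end, Lemma 4.1 gives $-1/x=\theta-\omega-F_0\log s+O(1/|\sigma|)$. So $\operatorname{Im}(1/x)$ is bounded along the orbit, whose tail lies in a tube over $S^\pm$ with $M=O(|\sigma|^{-\kappa})$. Moreover,
$$\zeta e^{i/x}(-x)^{-\beta+iF_0}=\sigma^{-\kappa+iF_0}\frac{\Gamma_2}{(-\Gamma_1)^\beta}\,e^{i\omega}\exp\frac i\sigma\Big(s+\frac1{\Gamma_1}+F_0\sigma\log(-\Gamma_1)\Big),$$
and similarly for $\eta$. Now apply (2.3). In the backward case $x=e^{-i\pi}\sigma(-\Gamma_1)$, which produces the factor $D$. ∎

### 4.3. The return map

For $|s|<\ell/4$ and $\arg\sigma$ near $0$ or $\pi$, both $\Phi_+$ and $\Phi_-$ are defined. There $\Phi_-=\mathcal H\circ\Phi_+$, where $\mathcal H$ is holomorphic and negligibly close to the identity on $|\operatorname{Im}\omega|<c/|\sigma|$, for some $c>0$.

Real $(\omega,\sigma)$ give homoclinic loops of size $O(|\sigma|)$. The right end is incoming if $\sigma>0$ and outgoing if $\sigma<0$. By (4.2) and the symmetry of the chart, the label at an end is expressed through the limiting values $(\omega,\sigma)$ at that end by
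$$
W=\operatorname{sgn}(\sigma)\,|\sigma|^{-\kappa+iF_0}e^{i\omega}\cdot
\begin{cases}e^{U(\sigma)+iV(\sigma)/\sigma}&\text{at the right end},\\ e^{U(-\sigma)-iV(-\sigma)/\sigma}&\text{at the left end}.\end{cases}\tag{4.3}
$$
For each sign of $\sigma$, these are bijections onto a neighborhood of $W=\infty$.

The loops thus define a return map $W_-=\mathcal E(W_+)$ near infinity, and
$$\mathcal E(W)=W\exp\big(\mathcal L(\rho)+O(\rho^{N-N_0})\big),\tag{4.4}$$
where
$$\rho=|W|^{-1/\kappa}=\sigma e^{-U(-\sigma)/\kappa},\qquad \mathcal L=U(\sigma)-U(-\sigma)+i\,\frac{V(\sigma)+V(-\sigma)}\sigma .$$

Since $\mathfrak h_0$ maps loops to loops, $\chi_-\circ\mathcal E=\widetilde{\mathcal E}\circ\chi_+$. Comparing moduli as $W\to\infty$ gives $|c_+|=|c_-|$. Comparing continuous arguments gives
$$\widetilde V(0)/\tilde\sigma=\varsigma V(0)/\sigma+O(1),$$
where $\sigma,\tilde\sigma>0$ correspond to $W$ and $\chi_+(W)$. Both $V(0)$ and $\widetilde V(0)$ are negative, so
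$$\varsigma=1,\qquad\tilde\kappa=\gamma\kappa,\qquad |c_\pm|=e^{\widetilde U(0)-\gamma U(0)}\big(V(0)/\widetilde V(0)\big)^{\tilde\kappa}.\tag{4.5}$$
In particular,
$$\chi_\pm(W)=c_\pm W|W|^\varpi,\qquad\varpi=\gamma-1+i\alpha .$$

We now express $\chi_\pm$ in the coordinates (4.3). For each end and each sign of $\sigma$, the result has the form
$$(\omega,\sigma)\mapsto\big(\omega+\mathsf a\log|\sigma|+\mathsf b(\sigma),\ \mathsf s(\sigma)\big),\qquad \mathsf a=F_0-\widetilde F_0-\alpha\kappa .\tag{4.6}$$
By (4.5), $\mathsf s$ is real-analytic at $0$, with $\mathsf s(0)=0$ and $\mathsf s'(0)=\widetilde V(0)/V(0)$. The poles coming from $V/\sigma$ and $\widetilde V/\tilde\sigma$ therefore cancel, and $\mathsf b$ is real-analytic at $0$ as well.

Let $L_-$ and $L_+$ be the maps (4.6) at the *right* end, for $\sigma>0$ and $\sigma<0$ respectively. We continue them analytically to $0\le\arg\sigma\le\pi$. They have the same $\mathsf s$, and
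$$L_+=L_-+(d,0),\qquad d=\arg(c_+/c_-)-i\pi\mathsf a .\tag{4.7}$$

## 5. From the return map to the Stokes map

### 5.1. Hyperbolic paths

Let $\varphi\in(-\pi/2,3\pi/2)$. A *transversal* for $\varphi$ is a line $s_0+e^{i\psi}\mathbb R\subset\Omega$ with
$$s_0\in i(-\ell,\ell),\qquad|\psi|<\pi/2,\qquad0<\varphi-\psi<\pi .\tag{5.1}$$
If $\arg\sigma=\varphi$ and $\theta$ is real, then $\operatorname{Im}\omega$ increases along a transversal, from $-\infty$ at the left end to $+\infty$ at the right end.

Let $\mathcal N$ be the union of the transversals with $(s_0,\psi)$ in a relatively compact open subrectangle of (5.1). It is admissible and star-shaped. For $k\in\mathbb C^2$, we write $p\oplus k$ for the point obtained from $p$ by adding $k$ to $(\omega,\sigma)$ and keeping $\theta$ fixed.

**Lemma 5.1.** *For $|\sigma|$ small and $\arg\sigma$ near $\varphi$, there is a function $k=O(|\sigma|^{N-N_0})$ such that $K(p)=p\oplus k(p)$ maps orbits of $\sigma\partial_s+\partial_\theta$ to orbits of (4.1). The function $k$ is holomorphic in $s\in\mathcal N$ and in $\sigma$, is periodic and $C^1$ in $\theta\in\mathbb R$, and tends to zero at the right end of each transversal. Different choices of $\mathcal N$ give the same $k$ for small $|\sigma|$.*

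*Proof.* We must solve $(\sigma\partial_s+\partial_\theta)k=R(p\oplus k)$. In terms of Fourier modes in $\theta$, we solve
$$k_l(s)=\frac1\sigma\int_{\infty_l}^se^{il(s'-s)/\sigma}\,[R(p\oplus k)]_l(s')\,ds',\tag{5.2}$$
where $\infty_l$ is the left end for $l>0$ and the right end for $l\le0$. By Cauchy's theorem we may integrate along a transversal through $s$. There the exponential has modulus at most one.

We work with bounded holomorphic functions of $s$, with values in the algebra of absolutely convergent Fourier series. The function $R(p\oplus k)$ is holomorphic and negligible for $|k|<c|\sigma|$ and $|\operatorname{Im}\theta|<1$. By Cauchy estimates, its norm and its Lipschitz constant in this algebra are negligible on the ball $\|k\|\le c|\sigma|/4$. Hence (5.2) is a contraction on this ball.

The decay at the right end follows by dominated convergence, and the regularity in $\theta$ follows from the differential equation. Any two choices of $\mathcal N$ are contained in a third, so uniqueness of the fixed point gives the last claim. ∎

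Put
$$I_-=(-\tfrac\pi2,\tfrac\pi2+\tfrac\pi\kappa),\qquad I_+=(\tfrac\pi2-\tfrac\pi\kappa,\tfrac{3\pi}2).$$

**Proposition 5.2.** *For $\arg\sigma\in I_\pm$, the composition $\Phi_\pm\circ K$, taken near the right ends of the transversals, defines a holomorphic map $\mathcal A_\pm(\omega,\sigma)$ with the following properties.*

(a) *Let $\varepsilon>0$, let $\arg\sigma$ range over a compact subset of $I_\pm$, and let $|\sigma|$ be small. Then $\mathcal A_\pm-\mathrm{id}$ is holomorphic and negligible on*
$$\operatorname{Im}\omega>\pm\operatorname{Re}(\ell/\sigma)+\varepsilon/|\sigma|,$$
*and it tends to zero as $\operatorname{Im}\omega\to\infty$.*

(b) *For $\arg\sigma$ near $\pi/2$ and $\operatorname{Im}\omega$ large, depending on $\sigma$,*
$$\mathcal S\circ\mathbf A\circ\mathcal A_-=\mathbf A\circ\mathcal A_+ .\tag{5.3}$$

*Proof.* The map $\Phi_\pm\circ K$ is holomorphic in $(s,\sigma)$ and is annihilated by $\sigma\partial_s+\partial_\theta$. So it is a holomorphic function of $(\omega,\sigma)$. The coefficients of $\Phi_\pm\circ K-(\omega,\sigma)$ with respect to $e^{il\omega}$ are locally constant in $s$, and hence do not depend on the transversal.

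Let $\varphi\in I_-$. Choose $\psi'<\psi$, both satisfying (5.1), and put $s_1=i\ell+\frac\varepsilon2e^{i\psi'}$ with $\varepsilon$ small. The line through $s_1$ with direction $\psi$ is a transversal. The rays with direction $\varphi$ that start on its part to the right of $s_1$ fill a wedge of opening less than $\pi$. This wedge lies in $\psi'\le\arg(s-i\ell)\le\varphi$, away from $i\ell$, so it is admissible. Lemma 4.2 therefore applies along this half-line. At $s_1$ we have $\operatorname{Im}\omega=-\operatorname{Im}(s_1/\sigma)$, which proves (a) for $\mathcal A_-$. For $\mathcal A_+$ we use backward rays, the vertex $-i\ell$, and $\psi'>\psi$.

For (b), fix $\sigma$ with argument near $\pi/2$, and take $s>0$ large. Then $K(s,\sigma,\theta)$ lies in a tube over the lower component of $S^+\cap S^-$, since $x\sim-\sigma/s$. Its forward and backward orbits stay in tubes over $S^-$ and $S^+$. So (5.3) follows from (4.2) and Lemma 2.3. ∎

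### 5.2. Factorization of the return map

**Proposition 5.3.** *For $\arg\sigma$ near $\pi/2$, $|\sigma|$ small and $\operatorname{Im}\omega$ large,*
$$\widetilde{\mathcal A}_\pm\circ L_\pm=L_\pm\circ\mathcal A_\pm .\tag{5.4}$$

*Proof.* Let $\arg\sigma$ be near $0$, and take a transversal through $s=0$. Forward rays from its right half satisfy the hypothesis of Lemma 4.2, and so do backward rays from its left half. Both do near $s=0$. Hence, for some $c>0$,
$$\mathcal A_-=\Phi_-\circ K\ \text{ on }\operatorname{Im}\omega>-c/|\sigma|,\qquad \mathcal B:=\Phi_+\circ K\ \text{ on }\operatorname{Im}\omega<c/|\sigma|$$
are holomorphic and negligibly close to the identity. They are invertible on slightly smaller domains, and
$$\mathcal H=\mathcal A_-\circ\mathcal B^{-1}.$$

Let $L$ be the map (4.6) for the left end and $\sigma>0$. The relation $\chi_-\circ\mathcal E=\widetilde{\mathcal E}\circ\chi_+$ says that $L_-\circ\mathcal H=\widetilde{\mathcal H}\circ L$ at real points, and hence near them. Therefore
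$$\widetilde{\mathcal A}_-^{-1}\circ L_-\circ\mathcal A_-=\widetilde{\mathcal B}^{-1}\circ L\circ\mathcal B .$$

The maps (4.6) shift $\operatorname{Im}\omega$ by a bounded amount. So, for fixed $\sigma$, the left side is holomorphic on an upper half-plane, and the right side on an overlapping lower half-plane. Each side differs from $(\omega,0)$ by a bounded function. By Liouville's theorem, this function is constant in $\omega$. Letting $\operatorname{Im}\omega\to\infty$ shows that both sides equal $L_-$.

This is (5.4) for the lower sign near $\arg\sigma=0$, and it continues analytically to $\arg\sigma$ near $\pi/2$. For the upper sign we start at $\arg\sigma=\pi$, where the roles of $\Phi_+$ and $\Phi_-$ are interchanged. ∎

### 5.3. Rigidity of the labels

**Proposition 5.4.** *Suppose that the unperturbed manifolds of $X_0$ are non-analytic. Then $\tilde\beta=\beta$ and $\widetilde F_0=F_0$. After a rotation of the coordinates of $\widetilde X_\lambda$ about the $x$-axis,*
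$$\chi_\pm=\mathrm{id},\qquad\widetilde{\mathcal E}=\mathcal E,\qquad\widetilde{\mathcal S}=\mathcal S .$$

*Proof.* Regard $W=Ae^{i\omega}$ and $v=AA^*=\sigma^{-2\kappa}e^{2U}$ as functions of $(\omega,\sigma)$. We replace $\sigma$ by the local coordinate
$$\xi=v^{-1/(2\kappa)}=\sigma e^{-U(\sigma)/\kappa}.$$
Define holomorphic functions $J_\pm$, for small $\xi$ with $\arg\xi\in I_\pm$, by
$$v\circ\mathcal A_\pm=v+J_\pm(\xi)\,W+O(W^2).$$
Proposition 5.2(a) and the Cauchy estimate for the coefficient of $e^{i\omega}$ give
$$|J_\pm(\xi)|\le|e^{k_\pm/\xi}|\,e^{o(1/|\xi|)},\qquad k_\pm=(\pm\ell-iV(0))e^{-U(0)/\kappa}\ne0,\tag{5.5}$$
uniformly on closed subsectors. By (5.3) and (2.4),
$$J_+-J_-=\mathcal C(v).\tag{5.6}$$

Next, $\tilde v\circ L_-=|c_-|^2v^\gamma$ and $\widetilde W\circ L_-=c_-v^{\varpi/2}W$. In particular, $\tilde\xi=\tilde v^{-1/(2\tilde\kappa)}$ is a constant positive multiple of $\xi$. Comparing the coefficients of $W$ in (5.4), and using (4.7), we get
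$$\widetilde J_-(\tilde\xi)=\gamma\bar c_-v^{\bar\varpi/2}J_-(\xi),\qquad\widetilde J_+(\tilde\xi)=e^{-id}\gamma\bar c_-v^{\bar\varpi/2}J_+(\xi).\tag{5.7}$$
So (5.6) for $\widetilde X_0$ reads
$$e^{-id}J_+-J_-=(\gamma\bar c_-)^{-1}v^{-\bar\varpi/2}\,\widetilde{\mathcal C}(|c_-|^2v^\gamma).\tag{5.8}$$

*Step 1: $e^{id}=1$.* Suppose not. Then each $J=J_\pm$ is a linear combination of the right sides of (5.6) and (5.8), and so extends to the Riemann surface of $\log\xi$. The first right side is invariant under rotation of $\xi$ by $\pi/\kappa$. The second is multiplied by a nonzero constant under rotation by $\pi/\tilde\kappa$. Applying the two corresponding difference operators, we find a relation
$$\sum_j\alpha_jJ(e^{i\psi_j}\xi)=0,\tag{5.9}$$
with finitely many constants $\alpha_j\ne0$ and distinct angles $\psi_j\in[0,\pi/\kappa+\pi/\tilde\kappa]\subset[0,2\pi)$.

The function $J$ satisfies a bound of the form (5.5), with some constant $k\ne0$, on an interval $I$ of directions of length $\pi+\pi/\min(\kappa,\tilde\kappa)$. If $\tilde\kappa<\kappa$, this follows from (5.7) and the bound for $\widetilde J_\pm$.

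Since $\kappa,\tilde\kappa>1$, the length of $I$ exceeds $\pi/\kappa+\pi/\tilde\kappa$. So there is an open sector of $\xi$ on which every $e^{i\psi_j}\xi$ has argument in $I$. The numbers $ke^{-i\psi_j}$ are distinct, so on some ray of this sector the numbers $\operatorname{Re}(ke^{-i\psi_j}/\xi)$ are distinct. Solve (5.9) for the term with the largest of them. It follows that $Je^{-k/\xi}$ is exponentially small on a ray with direction in $I$.

Consider the Phragmén–Lindelöf indicator of $Je^{-k/\xi}$, as a function of exponential type in $1/\xi$. It is nonpositive on $I$ and negative at one point. By trigonometric convexity, it is negative on all of $I$. But for a nonzero function, the values of the indicator in two opposite directions have nonnegative sum [13]. As $|I|>\pi$, we conclude that $J=0$.

Thus $J_+=J_-=0$, and $\mathcal C=0$ by (5.6). This contradicts Lemma 2.3.

*Step 2: $\varpi=0$.* By Step 1, the right sides of (5.6) and (5.8) agree, on the whole Riemann surface of $\log v$. Let $j\geq0$ be the order of $\widetilde{\mathcal C}$ at $0$, and let $v\to0^+$. Since $\mathcal C(0)\neq0$, we obtain
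$$2j\gamma=\bar\varpi=\gamma-1-i\alpha .$$
As $\gamma>0$, this forces $j=0$, $\gamma=1$ and $\alpha=0$.

*Step 3: Conclusion.* Now (4.5) gives $\tilde\kappa=\kappa$ and $|c_\pm|=1$. By (4.7), the identity $e^{id}=1$ gives $c_+=c_-$ and $\mathsf a=0$, so $\widetilde F_0=F_0$. After a rotation we have $c_\pm=1$, so $\chi_\pm=\mathrm{id}$ and $\widetilde{\mathcal E}=\mathcal E$.

Moreover, $L_+=L_-$ and $\widetilde{\mathbf A}\circ L_-=\mathbf A$. By (5.3) and (5.4), the maps $\mathcal S$ and $\widetilde{\mathcal S}$ agree for $v$ in an open set and all small $W\ne0$. The coefficients of their expansions in $W$ are entire in $v$, so $\widetilde{\mathcal S}=\mathcal S$. ∎

## 6. Completing the proof of Theorem 1.1

### 6.1. Formal equivalence

Let $\mathcal V_k$ be the real span of the planar fields
$$r^{2j}x^{k-2j}\partial_x,\qquad r^{2j+1}x^{k-2j-1}\partial_r,$$
with nonnegative exponents. Its dimension is $k+1$. In the step $k=2$ below, we omit $x^2\partial_x$ from $\mathcal V_2$ and $x^3\partial_x$ from $\mathcal V_3$.

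We use two kinds of coordinate changes:

- the changes $\mathrm{id}+O_{N+1}$, with their time factors, that raise the order $N$ in (2.1);
- the rotationally symmetric changes $\mathrm{id}+Y$, with $Y\in\mathcal V_k$ and $k\ge2$, which leave $\theta$ fixed.

On tubes, both kinds move $x$ by $O(|x|^3)$ and $(\zeta,\eta)$ by $O(|x|^{\beta+1})$. By (2.3) they preserve $\mathbf W_\pm$, and hence $\mathcal E$ and $\mathcal S$.

**Lemma 6.1.** *Under the conclusions of Proposition 5.4, such changes make $P$ and $\widetilde P$ agree to any order.*

*Proof.* Suppose that they agree through degree $k\ge2$, and take $N>k+N_0$. Let $B$ be the part of $\widetilde P-P$ of degree $k+1$. It lies in $\mathcal V_{k+1}$, also for $k=2$, because $\widetilde F_0=F_0$.

The difference $\widetilde\Gamma-\Gamma$ starts at order $\sigma^{k-1}$. Its coefficient solves the variational equation along $\Gamma(\cdot,0)$ with forcing $B$. Since the limits in Lemma 4.1 are uniform, the difference of the two pairs $(\operatorname{Re}\mathcal L,\rho\operatorname{Im}\mathcal L)$ is
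$$\mathcal M(B)\rho^{k-1}+O(\rho^k),$$
where $\mathcal M:\mathcal V_{k+1}\to\mathbb R^2$ is linear and depends only on $\beta$ and $k$. By (4.4) and $\widetilde{\mathcal E}=\mathcal E$, we have $\mathcal M(B)=0$. Also $\mathcal M([Q,Y])=0$ for every $Y\in\mathcal V_k$, because $\mathrm{id}+Y$ preserves the return map.

Order the monomials by their power of $r$. Then $Y\mapsto[Q,Y]$ is triangular, with diagonal entries $2j\kappa+k-2$ and $2j\kappa+k-1$. These are nonzero on $\mathcal V_k$, so the image has co-dimension one in $\mathcal V_{k+1}$.

It remains to show that $\mathcal M\neq0$, and for this we may take $P=Q$.

- For even $k$, let $B_k=r^k(x\partial_x+r\partial_r)$. Along the perturbed loop, $\partial_s\log\mathcal I(\Gamma)=\sigma^{k-1}\Gamma_2^k$. Hence $U(\sigma)-U(-\sigma)=-\kappa\sigma^{k-1}\int_{\mathbb R}\Gamma_2^k\,ds$.
- For odd $k$, let $B_k=r^{k-1}Q$. This is a change of time. It leaves $U$ unchanged, and changes $V(\sigma)+V(-\sigma)$ by $-\sigma^{k-1}\int_{\mathbb R}\Gamma_2^{k-1}ds+O(\sigma^k)$.

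In both cases $\mathcal M(B_k)\ne0$. Therefore $\ker\mathcal M=[Q,\mathcal V_k]$, and a change $\mathrm{id}+Y$ removes $B$. ∎

The orders of these changes tend to infinity. After finitely many of them, we may thus assume that $P=\widetilde P$, and that there are real formal series $\widehat h=\mathrm{id}+O(|p|^N)$ and $\widehat u$, with $\widehat u(0)=1$, such that
$$D\widehat h\cdot X_0=\widehat u\cdot\widetilde X_0\circ\widehat h .\tag{6.1}$$

Let $\Psi_\tau$ be the flow of $\widetilde X_0$. For any formal series $\widehat\tau=O(|p|^{N-1})$, the map $\Psi_{\widehat\tau}\circ\widehat h$ is again such an equivalence. To leading order, its $y$-component differs from that of $\widehat h$ by $z\widehat\tau$. Choosing $\widehat\tau$ degree by degree, we arrange that
$$\Delta(y\circ\widehat h)=0,\qquad\text{where}\quad\Delta w:=\frac{w-w|_{z=0}}z .\tag{6.2}$$

### 6.2. Convergence

**Proposition 6.2.** *The series $\widehat h$ converges.*

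*Proof.* Since $\widetilde{\mathcal S}=\mathcal S$, the two maps $(x,\widetilde{\mathbf N}_\pm)^{-1}\circ(x,\mathbf N_\pm)$ agree over the lower component of $S^+\cap S^-$. By reality they also agree over the upper one. They define a single holomorphic map $G=\mathrm{id}+O(|x|^{\beta+1})$ on
$$\mathcal D=\{0<|x|<\delta,\ \ |y|,|z|<|x|^\beta\}.$$
This map preserves $x$ and satisfies $\widetilde{\mathbf W}_\pm\circ G=\mathbf W_\pm$.

*Step 1: Imposing (6.2) on $G$.* Write
$$y\circ\Psi_\tau\circ G=y+\tau z+\mathcal R(\tau,p).$$
By (2.1), for small $|\tau|$,
$$\mathcal R(0,p)=O(|x|^{\beta+1}),\qquad\partial_\tau\mathcal R=O\big((|\tau|+|x|)|x|^\beta\big).$$
For a function $\tau(p)$, the condition $\Delta(y\circ\Psi_\tau\circ G)=0$ reads $\tau=-\Delta\mathcal R(\tau,\cdot)$. On bounded holomorphic functions on the bidisc over $x$, the operator $\Delta$ has norm at most $2|x|^{-\beta}$. So this equation is a contraction on a small ball of fixed radius. Its solution $\tau_G$ is holomorphic on $\mathcal D$, and we put $h=\Psi_{\tau_G}\circ G$.

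The same construction applies, for small $|x|$, to any $x$-preserving map $G'=\mathrm{id}+O(|x|^{\beta+1})$. On each bidisc,
$$\sup|\tau_G-\tau_{G'}|\le C|x|^{-\beta}\sup|G-G'|.\tag{6.3}$$

*Step 2: Comparing $h$ with $\widehat h$.* Let $h_n$ be the truncation of $\widehat h$ at degree $n>N$. Since $\dot x\sim x^2$ on tubes, there is $\tau_n=O(|x|^{N-2})$ such that $G_n=\Psi_{-\tau_n}\circ h_n$ preserves $x$. By (6.2) and uniqueness, $\tau_{G_n}=\tau_n$.

Consider
$$\mathbf F=\widetilde{\mathbf W}_\pm\circ h_n-\mathbf W_\pm=\widetilde{\mathbf W}_\pm\circ G_n-\widetilde{\mathbf W}_\pm\circ G$$
over $|\arg(\pm x)|\le2\pi/3$. There $E_\pm D\widetilde{\mathbf W}_\pm=O(1)$, by (2.2) and Cauchy estimates. The map $h_n$ solves (6.1) up to $O(|p|^{n+1})$, so along solutions of $X_0$,
$$E_\pm\,d\mathbf F/dx=O(|x|^{n-1}).$$
By (2.3), $\mathbf F$ tends to zero along the paths used in Lemma 2.1. Integrating along them gives $E_\pm\mathbf F=O(|x|^n)$. Hence $G_n-G=O(|x|^n)$, and by (6.3),
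$$h-h_n=O(|x|^{n-\beta})\quad\text{on }\mathcal D\text{ as }x\to0 .\tag{6.4}$$

*Step 3: Conclusion.* Expand $h$ on the Reinhardt domain $\mathcal D$ in monomials $x^jy^kz^l$, with $j\in\mathbb Z$ and $k,l\ge0$. By (6.4) and Cauchy estimates, each fixed coefficient of $h-h_n$ vanishes once $n$ is large. So the expansion of $h$ is $\widehat h$. Cauchy estimates on a single torus in $\mathcal D$ now bound its coefficients geometrically. ∎

By (6.1), the formal series $\widehat u$ is a quotient of convergent series, so it converges too. All the earlier changes of coordinates were real-analytic, with positive time factors. This proves Theorem 1.1. ∎

### 6.3. Proof of Corollary 1.2

(1) The invariance of $b$, $F_0$ and the formal class follows from Proposition 5.4 and Theorem 1.1. On the curve $\mathbf W_-=0$, Lemma 2.3 gives $\mathbf N_+=E_-\cdot(0,\mathcal C(0))$. By (2.2) and reality,
$$C_0=2^{-1/2}e^{-\pi F_0/2}|\mathcal C(0)|.$$
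The normalizing change $\mathrm{id}+O_3$ does not affect this limit. By Proposition 5.4, the Stokes maps of equivalent unfoldings are conjugate by a rotation, which preserves $|\mathcal C(0)|$.

(2) A rotationally symmetric field has the $x$-axis as an analytic invariant curve. By Theorem 1.1, an equivalence would make $\widehat\psi$ convergent.

(3) Take $j\ge\max(k,3)$ and $N>j+N_0$, and add $cB_j$ to (2.1). This does not change the $k$-jet. The construction in Lemma 2.1 is uniform in $c$, so $\mathcal C(0)\ne0$ for small $c$. If the values $c$ and $c'$ give equivalent unfoldings, their return maps are conjugate by a rotation. Then (4.4) gives $(c-c')\mathcal M(B_j)=0$, so $c=c'$. ∎

## References

[1] V. I. Arnold, V. S. Afrajmovich, Yu. S. Il'yashenko and L. P. Shil'nikov, *Bifurcation theory*, in Dynamical Systems V, Springer, 1994.

[2] M. Astorg, L. López-Hernanz and J. Raissy, *Parabolic implosion in dimension 2*, arXiv:2603.28577.

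[3] I. Baldomá, O. Castejón and T. M. Seara, *Exponentially small heteroclinic breakdown in the generic Hopf-zero singularity*, J. Dynam. Differential Equations 25 (2013), 335–392.

[4] I. Baldomá, S. Ibáñez and T. M. Seara, *Hopf-zero singularities truly unfold chaos*, Commun. Nonlinear Sci. Numer. Simul. 84 (2020), 105162.

[5] F. Bianchi, *Parabolic implosion for endomorphisms of $\mathbb C^2$*, arXiv:1607.08104.

[6] A. Bittmann, *Doubly-resonant saddle-nodes in $(\mathbb C^3,0)$ and the fixed singularity at infinity in Painlevé equations: analytic classification*, arXiv:1709.10333.

[7] H. W. Broer and G. Vegter, *Subordinate Šil'nikov bifurcations near some singularities of vector fields having low codimension*, Ergodic Theory Dynam. Systems 4 (1984), 509–525.

[8] J. Guckenheimer and P. Holmes, *Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields*, Springer, 1983.

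[9] Yu. Ilyashenko, Yu. Kudryashov and I. Schurov, *Global bifurcations in the two-sphere: a new perspective*, Invent. Math. 213 (2018), 461–506.

[10] K. U. Kristiansen, *A geometric approach to exponentially small splitting: The generic zero-Hopf bifurcation of co-dimension two*, arXiv:2603.12103.

[11] Yu. A. Kuznetsov, *Elements of Applied Bifurcation Theory*, 3rd ed., Springer, 2004.

[12] P. Lavaurs, *Systèmes dynamiques holomorphes: explosion de points périodiques paraboliques*, thesis, Université Paris-Sud, 1989.

[13] B. Ya. Levin, *Lectures on Entire Functions*, Amer. Math. Soc., 1996.

[14] S. Newhouse, J. Palis and F. Takens, *Bifurcations and stability of families of diffeomorphisms*, Publ. Math. IHÉS 57 (1983), 5–71.

[15] J. Ribón, *Topological rigidity of unfoldings of resonant diffeomorphisms*, arXiv:1206.2886.

[16] F. Takens, *Singularities of vector fields*, Publ. Math. IHÉS 43 (1974), 47–100.

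[17] H. Żołądek, *On the versality of a family of symmetric vector fields in the plane*, Math. USSR-Sb. 48 (1984), 463–492.
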